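\documentclass{article}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}

\newcommand{\calH}{\mathcal{H}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\diam}{\operatorname{diam}}

\title{On hypergraphs with few intersection sizes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Deza proved that a $k$-uniform hypergraph with a single intersection size is a sunflower or has at most $k^2-k+1$ edges. We show that a bound polynomial in $k$ holds for every fixed number $s$ of intersection sizes: if there is no sunflower with $r$ edges, then there are at most $C_sk^{O(s^2)}r^s$ edges. We also prove the Erd\H{o}s--Rado sunflower conjecture for hypergraphs with at most $k^{1/3}/\log k$ intersection sizes. Both results follow from a Ramsey theorem for few-distance sets in Euclidean space.
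\end{abstract}

\section{Introduction}

Much of extremal set theory asks how large a hypergraph can be once the intersections of its edges are restricted. For $L\subseteq\{0,\dots,k-1\}$, a $k$-uniform hypergraph ($k$-graph) is \emph{$L$-intersecting} if $|e\cap e'|\in L$ for all distinct edges $e,e'$. Ray-Chaudhuri and Wilson~\cite{RW} proved that an $L$-intersecting $k$-graph on $n$ vertices has at most $\binom{n}{s}$ edges, where $s=|L|$.

No bound independent of $n$ is possible, because of sunflowers. A \emph{sunflower} is a family of sets whose pairwise intersections all equal one set, the \emph{core}. The parts of the sets outside the core are the \emph{petals}. For $s=1$, Deza showed that sunflowers are the only obstruction.

\begin{theorem}[Deza~\cite{Deza}]\label{thm:deza}
A $\{\lambda\}$-intersecting $k$-graph with more than $k^2-k+1$ edges is a sunflower.
\end{theorem}

Cambie, Kim, Lee, Liu and Tran~\cite{CKLLT} recently proved an analogue for the \emph{order}, the number of non-isolated vertices, which is asymptotically tight for $\lambda=o(k)$. So with one intersection size, the size and the order are both polynomial in $k$.

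With no restriction on $L$, they can be exponential. Erd\H{o}s and Rado~\cite{ER} proved that a $k$-graph containing no sunflower with $r$ edges has at most $k!(r-1)^k$ edges, and conjectured the bound $C_r^k$. The work of Alweiss, Lovett, Wu and Zhang~\cite{ALWZ}, as refined in~\cite{BCW}, gives $(Cr\log k)^k$. The case of $s$ intersection sizes was studied by Heged\H{u}s~\cite{Hegedus} and by Chizewer~\cite{Chizewer}, who obtained the bound $(s+1)^k\max\{r-1,k^2-k+1\}^s$. Their bounds are exponential in $k$ already for $s=2$, and we know of no earlier subexponential bound for general $L$ of any size $s\ge3$.

Our main result shows that the polynomial behaviour in Deza's theorem persists for every $s$. Throughout, logarithms are to base $2$, constants in $O(\cdot)$ are absolute, and $C_s$, $c_s$ and the constants in $O_s(\cdot)$ are positive and depend only on $s$.

\begin{theorem}\label{thm:main}
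Let $k\ge2$, $s\ge1$ and $r\ge3$. Let $\calH$ be an $L$-intersecting $k$-graph with $|L|=s$ that contains no sunflower with $r$ edges. Then
\[
|E(\calH)|\le C_s\,k^{O(s^2)}\,r^s
\qquad\text{and}\qquad
|E(\calH)|\le 2^{O(s^3\log^3k)}\,r^s .
\]
In particular, $|E(\calH)|\le (Cr)^k$ for an absolute constant $C$ whenever $s\le k^{1/3}/\log k$.
\end{theorem}

The order of $\calH$ is at most $k|E(\calH)|$, so it obeys bounds of the same form. The factor $r^s$ is best possible, and the exponent of $k$ cannot be smaller than $s$ (Proposition~\ref{prop:lower}).

We deduce Theorem~\ref{thm:main} from a geometric statement. For $k\ge2$, call a set $P$ in a Euclidean space of any dimension a \emph{$(k,s)$-set} if $|P|\le2^k$, it determines at most $s$ distances, and any two different squared distances differ by at least $\diam(P)^2/k$. Let $\omega(P)$ be the largest size of a subset of $P$ in which all distances are equal.

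\begin{theorem}\label{thm:geo}
Every $(k,s)$-set $P$ satisfies
\[
\text{\rm(i)}\quad \omega(P)\ge c_s\,k^{-O(s)}\,|P|^{1/s},
\qquad\qquad
\text{\rm(ii)}\quad \omega(P)\ge 2^{-O(s^2\log^3k)}\,|P|^{1/s}.
\]
\end{theorem}

Some separation of the distances is necessary. Every graph is realised by a two-distance set, so without it Ramsey's theorem gives the truth, which is logarithmic in $|P|$.

We give two further consequences. A \emph{kernel} of an intersecting hypergraph is a vertex set inside which any two edges, equal or not, still meet. A smallest kernel of an intersecting $k$-graph can have order of magnitude $\binom{2k}{k}$; see~\cite{EL,Majumder,IKLLS}. This is the origin of the exponential term in~\cite[Theorem 1.3]{CKLLT}. Large kernels turn out to require many intersection sizes.

\begin{corollary}\label{cor:kernel}
If $|L|=s$ and $0\notin L$, then every $L$-intersecting $k$-graph has a kernel of size at most $C_sk^{O(s^2)}$.
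\end{corollary}

Deza, Erd\H{o}s and Frankl~\cite{DEF} sharpened the Ray-Chaudhuri--Wilson bound for large $n$, with a threshold exponential in $k$. For fixed $s$, we make the threshold polynomial.

\begin{corollary}\label{cor:DEF}
If $|L|=s$ and $n\ge C_sk^{O(s^2)}$, then every $L$-intersecting $k$-graph on $n$ vertices has at most $\prod_{l\in L}\frac{n-l}{k-l}$ edges.
\end{corollary}

The closest earlier work is that of Jin, Milojevi\'c, Tomon and Zhang~\cite{JMTZ}. They proved that a graph with average degree $d$ and smallest eigenvalue at least $-d^\gamma$ has a clique of size $d^{1-O(\gamma)}$. The case $s=2$ of Theorem~\ref{thm:geo}(i) is essentially a Ramsey-type form of their result, and Lemma~\ref{lem:decay} adapts their recursion for eigenvalue sums under entrywise squaring. Passing from a small factorization norm to a dense pair of sets by counting $4$-cycles is an idea of Balla, Hambardzumyan and Tomon~\cite{BHT}. Lemma~\ref{lem:flat} is a robust version of the polynomial method for few-distance sets~\cite{BBS}, and Section~\ref{sec:hyper} uses the delta-system method of~\cite{DEF}.

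\section{Few-distance sets}\label{sec:prelim}

This section sets up the tools common to both parts of Theorem~\ref{thm:geo}. Note that subsets of a $(k,s)$-set are $(k,s)$-sets.

In all lemmas of Sections~\ref{sec:prelim}--\ref{sec:poly}, $P$ is a $(k,s)$-set with at least two distances, so $s\ge2$. We rescale $P$ so that its smallest squared distance is $D$ and its largest is $D+1$. Put
\[
d(x,y)=|x-y|^2-D\quad(x\ne y),\qquad d(x,x)=0,
\]
and let $W$ be the set of values of $d$. Then $\{0,1\}\subseteq W\subseteq[0,1]$ and $D+1\le k$, and distinct elements of $W$ differ by at least $1/k$.

For $\lambda\in W$, let $A_\lambda$ be the adjacency matrix of the graph of pairs $x\neq y$ with $d(x,y)=\lambda$. A \emph{distance graph} is a sum $A$ of distinct matrices $A_\lambda$. The \emph{density} of a pair of non-empty, possibly overlapping, sets $X,Y\subseteq P$ is the mean of $A$ on $X\times Y$.

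Given a point $c$ of the ambient space, put $a(x)=|x-c|^2-D/2$ and $\Gamma(x,y)=2\langle x-c,y-c\rangle$. The matrix $\Gamma$ is positive semidefinite, and
\begin{equation}\label{eq:gram}
\Gamma(x,y)=a(x)+a(y)-d(x,y)\quad(x\ne y),\qquad \Gamma(x,x)=D+2a(x).
\end{equation}
Let $\mu_{X,Y}$ be the average of the uniform measures on $X$ and on $Y$. Suppose that $|X|,|Y|\ge k$ and that $c$ is the centroid of $\mu=\mu_{X,Y}$. Then
\[
a(x)=\sum_y\mu(y)d(x,y)-\frac12\sum_{y,z}\mu(y)\mu(z)d(y,z)-D\mu(x)+\frac D2\sum_y\mu(y)^2,
\]
and hence
\begin{equation}\label{eq:centroid}
|a(x)|\le2\qquad\text{and}\qquad \Gamma(x,x)\le3k\qquad\text{for all }x\in P.
\end{equation}

For a matrix $F$ indexed by $P$ and a probability measure $\mu$ on $P$, write
\[
F_\mu=\Big(\sqrt{\mu(x)\mu(y)}\,F(x,y)\Big)_{x,y\in P},\qquad
F_{X,Y}=\Big(F(x,y)/\sqrt{|X||Y|}\Big)_{x\in X,\,y\in Y}.
\]
Let $[M]_n$ be the sum of the $n$ largest singular values of a matrix $M$. This is a norm, and it is monotone on positive semidefinite matrices. \emph{All products and powers of matrices indexed by $P$ are entrywise.} By the Schur product theorem, $0\preceq F'\preceq F$ implies $0\preceq F'^j\preceq F^j$. Also, $\operatorname{rank}F^j\le(\operatorname{rank}F)^j$.

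The \emph{factorization norm} $\gamma_2(F)$ is the minimum of $\max_x|u_x|\cdot\max_y|v_y|$ over all representations $F(x,y)=\langle u_x,v_y\rangle$. It is a norm, it is submultiplicative for the entrywise product, and it bounds the sum of all singular values of $F_\mu$ and of $F_{X,Y}$.

\begin{lemma}\label{lem:gamma}
We have $\sum_{\lambda\in W}\gamma_2(A_\lambda)\le B$, where $B:=k^{5s}$.
\end{lemma}

\begin{proof}
Take a point of $P$ as the origin, so that $|x|^2\le k$ on $P$. For $\lambda'\in W$, the matrix $|x|^2+|y|^2-2\langle x,y\rangle-D-\lambda'$ has factorization norm at most $5k$. The matrix $1_{x\ne y}$ has factorization norm at most $2$. Since
\[
A_\lambda(x,y)=1_{x\ne y}\prod_{\lambda'\in W\setminus\{\lambda\}}\frac{|x-y|^2-D-\lambda'}{\lambda-\lambda'},
\]
we get $\gamma_2(A_\lambda)\le2(5k^2)^{s-1}$. As $|W|\le k+1$, the sum is at most $(5k^2)^s\le B$.
\end{proof}

The next lemma turns $4$-cycles into a dense pair of neighbourhoods.

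\begin{lemma}\label{lem:nbhd}
Let $(X,Y)$ have density $p>0$ in a distance graph $A$, and put $\ell=\log(8/p)$. There are sets $X_1,X'\subseteq X$ and $Y_1,Y'\subseteq Y$ with the following properties.
\begin{enumerate}
\item[\rm(1)] The ratios $|X_1|/|X|$ and $|Y_1|/|Y|$, and the density $p_1$ of $(X_1,Y_1)$, are all at least $p/(2\ell^2)$.
\item[\rm(2)] The ratios $|X'|/|X|$ and $|Y'|/|Y|$ are at least $p/4$. The density of $(X',Y')$ is at least $\sum_i\sigma_i^4/(16\ell^4p_1^3)$, where the $\sigma_i$ are the singular values of $A_{X_1,Y_1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The $X\times Y$ submatrix of $A$ has $e=p|X||Y|$ ones. Rows with fewer than $p|Y|/4$ ones and columns with fewer than $p|X|/4$ ones contain at most $e/2$ of them. Split the other rows into at most $\ell$ classes so that the row sums within a class differ by a factor of at most $2$, and do the same for the columns. Some pair of classes $X_1,Y_1$ spans $e_1\ge e/(2\ell^2)$ ones. This gives (1).

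Each $x\in X_1$ has at most $2e/|X_1|$ neighbours in $Y$, and each $y\in Y_1$ has at most $2e/|Y_1|$ neighbours in $X$. Among the pairs $(N(y)\cap X,\,N(x)\cap Y)$ with $(x,y)\in X_1\times Y_1$ adjacent, let $(X',Y')$ have the largest density $\rho$. Now $(|X_1||Y_1|)^2\sum_i\sigma_i^4$ counts the tuples $(x,x',y,y')\in X_1^2\times Y_1^2$ in which $x$ and $x'$ are both adjacent to $y$ and $y'$. Choosing $(x,y)$ first gives
\[
\sum_i\sigma_i^4\le\frac{e_1\cdot\rho\cdot4e^2}{(|X_1||Y_1|)^3}=4\rho p_1^3\Big(\frac e{e_1}\Big)^2\le16\ell^4p_1^3\rho. \qedhere
\]
\end{proof}

\begin{lemma}\label{lem:sparse}
Suppose that a distance graph has average degree $\Delta\ge1$ on $S\subseteq P$. Then there are $X,Y\subseteq S$ with $|X|,|Y|\ge\Delta/4$ and density at least $q:=k^{-20s}$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:nbhd} to $(S,S)$. Here $p=\Delta/|S|\ge2^{-k}$, so $\ell\le3k$. We have $\sum\sigma_i^2=p_1$, and $\sum\sigma_i\le B$ by Lemma~\ref{lem:gamma}. H\"older's inequality gives $p_1^3\le B^2\sum\sigma_i^4$. So the resulting density is at least $1/(16(3k)^4B^2)\ge q$.
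\end{proof}

We will also use Tur\'an's theorem: a graph with $N$ vertices and average degree $\Delta$ has an independent set of size at least $N/(\Delta+1)$.

\section{Sets with a growing number of distances}\label{sec:uniform}

Here we prove Theorem~\ref{thm:geo}(ii). The plan is to discard the large distances while keeping many closest pairs. We first show that few points of $P$ lie near any low-dimensional subspace. Fix $\eps=1/280$.

\begin{lemma}\label{lem:flat}
Let $c$ be a point such that $|a(x)|\le2$ for all $x\in P$, and let $\Pi$ be an orthogonal projection of rank at most $n$, where $n\ge1$. Then all but at most $(nk)^{O(s\log k)}$ points $x\in P$ satisfy $|\Pi(x-c)|^2\le a(x)+\eps$.
\end{lemma}

\begin{proof}
Fix a multiple $\alpha\in[-2,2]$ of $\eps/2$. Let $V$ be the set of points that violate the inequality and have $\alpha-\eps/2<a(x)\le\alpha$. There are $O(1)$ choices of $\alpha$, so it suffices to bound $|V|$. Assume $V\neq\varnothing$, restrict all matrices to $V$, and let $\mu$ be uniform on $V$. Put $R=2\alpha+6\in[2,10]$, and let $j=O(s\log k)$ be the least integer with $(1+\eps/10)^j\ge B+1$.

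Let $F(x,y)=\Gamma(x,y)+6$ and $F'(x,y)=2\langle\Pi(x-c),\Pi(y-c)\rangle+6$. Then $0\preceq F'\preceq F$, the rank of $F'$ is at most $n+1$, and $F'(x,x)\ge R+\eps$. Hence
\[
(R+\eps)^j\le\operatorname{tr}\,(F'^j)_\mu\le\big[(F^j)_\mu\big]_{(n+1)^j}.
\]
By \eqref{eq:gram}, the off-diagonal part of $F^j$ is $\sum_\lambda A_\lambda(x,y)\,(b_\lambda(x)+b_\lambda(y))^j$, where $b_\lambda=a+3-\lambda/2$ takes values in $[0,R/2]$. Its factorization norm is therefore at most $BR^j$. The diagonal entries of $F^j$ are at most $(6k)^j$. Thus
\[
(B+1)R^j\le(R+\eps)^j\le BR^j+\frac{(n+1)^j(6k)^j}{|V|},
\]
and so $|V|\le(6k(n+1))^j$.
\end{proof}

\begin{lemma}\label{lem:zoom}
There are $M=2^{O(s^2\log^2k)}$ and $Q=2^{O(s\log^2k)}$, both at least $1$, such that the following holds. If $A_0$ has average degree $\Delta\ge M$ on $P$, then there is a non-empty $P'\subseteq P$ on which $d<1/2$ and $A_0$ has average degree at least $\Delta/Q$.
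\end{lemma}

\begin{proof}
We first find a small ball that contains many edges of $A_0$.

\begin{claim}\label{clm:ball}
There are a point $c_0$ and a set $Z\subseteq P$ such that $|z-c_0|^2\le D/2+1/20$ for all $z\in Z$, and $A_0$ has average degree at least $q^4\Delta/128$ on $Z$.
\end{claim}

\begin{proof}[Proof of the claim]
Lemma~\ref{lem:sparse} gives $X,Y$ of size at least $\Delta/4$ with density at least $q$ in $A_0$. Let $c$ be the centroid of $\mu=\mu_{X,Y}$. For $M\ge4k$, \eqref{eq:centroid} holds. Put $n=\lceil144k^2/(q\eps^2)\rceil=k^{O(s)}$. Let $\Pi$ project onto the span of $n$ leading eigenvectors of the covariance operator of $\mu$, or onto the whole space if its dimension is smaller. Write $\bar x=\Pi(x-c)$.

The eigenvalues of $\Gamma_\mu$ sum to at most $3k$, so each one after the first $n$ is at most $3k/n$. Therefore
\[
\sum_{x,y}\mu(x)\mu(y)\big(\Gamma(x,y)-2\langle\bar x,\bar y\rangle\big)^2\le 9k^2/n .
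\]
The uniform measure on $X\times Y$ is at most $4\mu\times\mu$. So $|\Gamma(x,y)-2\langle\bar x,\bar y\rangle|>\eps$ for at most a $q/4$ fraction of the pairs in $X\times Y$. By Lemma~\ref{lem:flat}, only $2^{O(s^2\log^2k)}$ points violate $|\bar x|^2\le a(x)+\eps$. For a suitable $M$, these points lie in at most a $q/4$ fraction of the pairs.

Call $(x,y)\in X\times Y$ \emph{good} if $A_0(x,y)=1$ and it is of neither exceptional kind. At least a $q/2$ fraction of the pairs are good. For a good pair, \eqref{eq:gram} gives $2\langle\bar x,\bar y\rangle\ge a(x)+a(y)-\eps$, that is,
\[
\big(a(x)+\eps-|\bar x|^2\big)+\big(a(y)+\eps-|\bar y|^2\big)+|\bar x-\bar y|^2\le3\eps .
\]
All three terms are non-negative, so each is at most $3\eps$.

By the Cauchy--Schwarz inequality, the bipartite graph of good pairs has at least $(q/2)^4|X|^2|Y|^2$ homomorphic $4$-cycles. So for some good pair $(x_0,y_0)$, there are at least $(q/2)^4|X||Y|$ good pairs between the good neighbours of $y_0$ and the good neighbours of $x_0$. Let $Z$ be the union of these two neighbourhoods. The average degree of $A_0$ on $Z$ is at least
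\[
(q/2)^4|X||Y|/(|X|+|Y|)\ge q^4\Delta/128.
\]
Put $c_0=c+\bar x_0$. Every $z\in Z$ has $a(z)-|\bar z|^2\le2\eps$ and $|\bar z-\bar x_0|\le2\sqrt{3\eps}$. Hence
\[
|z-c_0|^2=|z-c|^2-|\bar z|^2+|\bar z-\bar x_0|^2\le D/2+14\eps=D/2+1/20. \qedhere
\]
\end{proof}

Let $G$ be the graph on $Z$ of pairs with $d\ge1/2$. Let $j=O(s\log k)$ be the least odd positive integer with $4^j\ge8/q$, and put $\Delta_0=4(10k)^j$.

\begin{claim}\label{clm:degenerate}
Every induced subgraph of $G$ has average degree at most $\Delta_0$.
\end{claim}

\begin{proof}[Proof of the claim]
Suppose that one has average degree $\Delta'\ge1$. Lemma~\ref{lem:sparse} gives $X',Y'\subseteq Z$ of size at least $\Delta'/4$ with density at least $q$ in $G$. Let $\mu=\mu_{X',Y'}$, and define $\Gamma$ using the point $c_0$. On $Z$, by \eqref{eq:gram}, the diagonal entries of $\Gamma$ are at most $k$, the other entries are at most $1/10$, and the entries on edges of $G$ are at most $-2/5$. Since $\Gamma^j\succeq0$ and $j$ is odd,
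\[
0\le\sum_{x,y}\mu(x)\mu(y)\Gamma(x,y)^j\le10^{-j}-\frac q4\Big(\frac25\Big)^j+\frac{4k^j}{\Delta'}\le-10^{-j}+\frac{4k^j}{\Delta'} .
\]
Thus $\Delta'\le\Delta_0$.
\end{proof}

By Claim~\ref{clm:degenerate}, we can order $Z$ so that each point has at most $\Delta_0$ earlier neighbours in $G$. Sample the points independently with probability $\pi=1/(4\Delta_0)$, and keep the sampled points that have no earlier sampled neighbour in $G$. The kept set is independent in $G$, and its expected size is at most $\pi|Z|$. An edge of $A_0$ is not an edge of $G$, so both its ends are kept with probability at least $\pi^2(1-2\Delta_0\pi)=\pi^2/2$. Hence on some non-empty outcome $P'$, the average degree of $A_0$ is at least $\pi/2$ times its average degree on $Z$. We may take $Q=1024\Delta_0q^{-4}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:geo}(ii)]
Write $\omega=\omega(P)$ and $z=\lceil\log k\rceil$. Let $S\subseteq P$ have at least two points, and let $\Delta$ be the average degree of its graph of closest pairs.

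Suppose that $\Delta\ge MQ^z$. Starting from $S$, apply Lemma~\ref{lem:zoom} as long as there are at least two distances. Each application preserves the smallest distance. It more than halves the difference between the largest and the smallest squared distance, and this difference is either zero or at least $\diam(S)^2/k$. So after at most $z$ steps we reach an equidistant set with average degree at least $\Delta/Q^z$. This gives $\Delta\le Q^z\omega$.

In all cases, therefore, $\Delta+1\le2MQ^z\omega$. By Tur\'an's theorem, $S$ has a subset of size at least $|S|/(2MQ^z\omega)$ with fewer distances. Starting from $P$, we reach a single point in at most $s$ such steps. Hence $|P|\le(2MQ^z\omega)^s$, and $2MQ^z=2^{O(s^2\log^3k)}$.
\end{proof}

\section{Sets with a fixed number of distances}\label{sec:poly}

We turn to Theorem~\ref{thm:geo}(i). Powers of degree $s\log k$ are now too expensive, so we work at a scale where $W$ has a gap and use only powers of degree at most $2s$.

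The $s-1$ open intervals $(\theta,20\theta)$ with $\theta\in\{20^{-1},\dots,20^{-(s-1)}\}$ are disjoint and avoid $0$ and $1$. So one of them contains no element of $W$, and we fix this $\theta$. The \emph{near graph} consists of the pairs with $d\le\theta$, and the \emph{far graph} of the pairs with $d\ge20\theta$. Both have edges, and every pair of distinct points lies in exactly one of them. Put
\[
H=(3k)^s\qquad\text{and}\qquad m=H^{22}.
\]

The key fact is that the singular values of both graphs decay at a rate that does not depend on $k$.

\begin{lemma}\label{lem:decay}
There is $K=K(s)\ge1$ such that the following holds. If $A$ is the near graph or the far graph and $|X|,|Y|\ge m$, then the singular values $\sigma_1\ge\sigma_2\ge\cdots$ of $A_{X,Y}$ satisfy $\sigma_n\le Kn^{-9/10}$. In particular,
\begin{equation}\label{eq:tail}
\sum_{i>n}\sigma_i^2\le2K^2n^{-4/5}\qquad\text{for all }n\ge1.
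\end{equation}
\end{lemma}

\begin{proof}
Let $c$ be the centroid of $\mu=\mu_{X,Y}$, and abbreviate $[F_\mu]_n$ to $[F]_n$. We record three facts.
\begin{enumerate}
\item[(a)] Multiplying $F(x,y)$ by $u(x)v(y)$ multiplies $[F]_n$ by at most $\|u\|_\infty\|v\|_\infty$.
\item[(b)] If $F$ is diagonal with entries of absolute value at most $b$, then $[F]_n\le b\min\{1,n/m\}$.
\item[(c)] If $F\succeq0$, then $[F]_n^2\le[F^2]_{n^2}$.
\end{enumerate}
Fact (a) is standard, and (b) holds because $\mu(x)\le1/m$. For (c), work on the support of $\mu$, and let $F'_\mu$ be the truncation of $F_\mu$ to its $n$ largest eigenvalues. Then $0\preceq F'^2\preceq F^2$ and $\operatorname{rank}F'^2\le n^2$. So
\[
[F^2]_{n^2}\ge\sum_x\mu(x)F'(x,x)^2\ge\Big(\sum_x\mu(x)F'(x,x)\Big)^2=[F]_n^2 .
\]

Let $T(n)=\max_{0\le j<s}[\Gamma^j]_n$, where $\Gamma^0$ is the all-ones matrix. By \eqref{eq:centroid}, $1\le T(n)\le H$.

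\begin{claim}\label{clm:T}
We have $T(n)=O_s(n^{1/10})$.
\end{claim}

\begin{proof}[Proof of the claim]
Let $j<s$. Reduce $(u+v-w)^{2j}$, as a polynomial in $w$, modulo the monic polynomial $\prod_{\lambda\in W}(w-\lambda)$, and then substitute $w=u+v-g$. As $W\subseteq[0,1]$, the result has $O_s(1)$ terms, coefficients of size $O_s(1)$, and degree less than $s$ in $g$. By \eqref{eq:gram}, it follows that $\Gamma^{2j}$ agrees off the diagonal with a combination of $O_s(1)$ matrices
\begin{equation}\label{eq:basis}
a(x)^\alpha a(y)^\beta\,\Gamma(x,y)^i,\qquad i<s,\quad\alpha,\beta\le2s,
\end{equation}
with coefficients of size $O_s(1)$. On the diagonal the discrepancy is $O_s(H^2)$. Facts (a)--(c) and \eqref{eq:centroid} now give $T(n)^2=O_s\big(T(n^2)+H^2n^2/m\big)$. Thus there is $K_1=K_1(s)\ge1$ such that
\[
T(n)^2\le K_1T(n^2)\qquad\text{whenever }n^2\le H^{20}.
\]
Given $n\ge2$, let $h\ge0$ be least with $n^{2^{h+1}}>H^{20}$. Applying the last inequality $h$ times gives
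\[
T(n)/K_1\le\big(T(n^{2^h})/K_1\big)^{2^{-h}}\le H^{2^{-h}}<n^{1/10}.
\]
Finally, $T(1)\le T(2)$.
\end{proof}

Take a smooth function that equals $1$ on $(-\infty,\theta]$ and $0$ on $[20\theta,\infty)$, with its first $s$ derivatives of size $O_s(1)$. Its divided differences at the points of $W$ have size $O_s(1)$. By Newton's interpolation formula, the near graph agrees off the diagonal with a polynomial in $d$ of degree less than $s$ whose coefficients have size $O_s(1)$. The same then holds for the far graph.

So $A$ is a combination of the matrices \eqref{eq:basis} with coefficients of size $O_s(1)$, plus a diagonal matrix with entries of size $O_s(H)$. We have $H\min\{1,n/m\}\le n^{1/10}$, as one sees by treating $n\ge H^{10}$ and $n<H^{10}$ separately. Hence $[A]_n=O_s(n^{1/10})$. The uniform measures on $X$ and $Y$ are at most $2\mu$, so (a) gives $n\sigma_n\le[A_{X,Y}]_n\le2[A]_n$.
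\end{proof}

This decay lets us raise the density almost to $1$ at polynomial cost.

\begin{lemma}\label{lem:dense}
There is $\Lambda=C_sk^{O(s)}$, at least $1$, such that the following holds. If the near graph or the far graph has average degree $\Delta\ge\Lambda$ on $S\subseteq P$, then there are $X,Y\subseteq S$ with $|X|,|Y|\ge m\Delta/\Lambda$ and density at least $1-\theta/2$ in that graph.
\end{lemma}

\begin{proof}
Let $\Lambda=C_smq^{-7}$ with $C_s$ large. Start with the pair given by Lemma~\ref{lem:sparse}. We shrink it in two phases, during which its density $p$ only increases. Both sets will always have size at least $c_sq^4\Delta$, with $c_s$ independent of $C_s$. This is at least $m\Delta/\Lambda$ and at least $128mq^{-3}$.

\emph{Phase 1: from $q$ to a constant.} Apply Lemma~\ref{lem:nbhd} to the current pair. Since $p\ge q$ and $\ell\le8/q$, we have $|X_1|,|Y_1|\ge m$. By \eqref{eq:tail} with $n=\lceil(4K^2/p_1)^{5/4}\rceil$, the first $n$ singular values of $A_{X_1,Y_1}$ have squares summing to at least $p_1/2$. Thus $\sum\sigma_i^4\ge p_1^2/(4n)$, which is at least $p_1^{13/4}/O_s(1)$. The new pair $(X',Y')$ therefore has density at least $p^{1/4}/O_s(\ell^5)$. This is at least $\sqrt p$ when $p\le p_*$, for a suitable $p_*=p_*(s)\le1/4$.

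We repeat this step while $p\le p_*$. After $i$ steps we have $p\ge q^{2^{-i}}$, and the next step keeps a fraction at least $p/4\ge p^2$ of each set. So the phase ends, having kept a fraction at least $q^4$ of each set.

\emph{Phase 2: from a constant to $1-\theta/2$.} Suppose that $p_*<p<1-\theta/2$. Let $F=A-p$, and let $\tau_i$ be the singular values of $F_{X,Y}$. Then $\sum\tau_i^2=p(1-p)\ge\eta$, where $\eta=p_*20^{-s}$. As $F-A$ has rank one, $\tau_{i+1}\le\sigma_i(A_{X,Y})$. Choose $n=n(s)$ with $2K^2n^{-4/5}\le\eta/2$. By \eqref{eq:tail},
\[
\sum_i\tau_i^4\ge\beta:=\frac{\eta^2}{4(n+1)} .
\]
The left side is the mean of $F(x',y')F(x,y')F(x',y)F(x,y)$ over $x,x'\in X$ and $y,y'\in Y$. So for some $x',y'$, the mean of $F(x,y')F(x',y)F(x,y)$ over $X\times Y$ has absolute value at least $\beta$.

Each of $F(\cdot,y')$ and $F(x',\cdot)$ takes at most two values, all in $[-1,1]$. They split $X\times Y$ into at most four rectangles, and on one of these the sum of $F$ has absolute value at least $\beta|X||Y|/4$. The sums over all the rectangles add up to zero, so one of them is at least $\beta|X||Y|/12$. This rectangle keeps a fraction at least $\beta/12$ of each set and has density at least $p+\beta/12$. After $O_s(1)$ such steps the density is at least $1-\theta/2$.
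\end{proof}

\begin{lemma}\label{lem:split}
There are $P_1,P_2\subseteq P$ with $|P_1||P_2|\ge|P|/(8\Lambda^2)$ such that all pairs in $P_1$ are near and all pairs in $P_2$ are far.
\end{lemma}

\begin{proof}
Let $\Delta$ be the average degree of the near graph. Tur\'an's theorem gives $P_2$ with $|P_2|\ge|P|/(\Delta+1)$. If $\Delta<\Lambda$, take $P_1$ to be a single point.

Otherwise, let $X,Y$ be given by Lemma~\ref{lem:dense} for the near graph. Let $Z$ consist of the points of $X$ that are near to at least $(1-\theta)|Y|$ points of $Y$. Then $|Z|\ge|X|/2$. Writing $d(U,U')$ for the mean of $d$ on $U\times U'$, we have $d(\{z\},Y)\le2\theta$ for all $z\in Z$.

Suppose that the far graph has average degree at least $\Lambda$ on $Z$. Lemma~\ref{lem:dense} then gives $X',Y'\subseteq Z$ of size at least $m$ with $d(X',Y')\ge10\theta$. Let $w=u_{X'}+u_{Y'}-2u_Y$, where $u_U$ is the uniform measure on $U$. Since $\sum_xw(x)=0$,
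\[
\sum_{x,y}w(x)w(y)d(x,y)=-2\Big|\sum_xw(x)x\Big|^2+D\sum_xw(x)^2\le\frac{16k}m\le\theta .
\]
Expanding the left side and using $d\ge0$, we obtain
\[
20\theta\le2d(X',Y')\le4d(X',Y)+4d(Y',Y)+\theta\le17\theta,
\]
a contradiction.

Tur\'an's theorem now gives $P_1\subseteq Z$ with no far pair and $|P_1|\ge|Z|/(2\Lambda)\ge\Delta/(4\Lambda^2)$. As $\Delta\ge1$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:geo}(i)]
We show by induction on $t\in\{1,\dots,s\}$ that every $S\subseteq P$ with at most $t$ distances satisfies
\[
|S|\le(8\Lambda^2)^{t-1}\omega(P)^t .
\]
This is clear for $t=1$. If $S$ has exactly $t\ge2$ distances, apply Lemma~\ref{lem:split} to $S$. There are $t_1\ge1$ near distances and $t_2\ge1$ far distances, with $t_1+t_2=t$. The induction hypothesis for $P_1$ and $P_2$ gives the bound for $S$. Taking $t=s$ yields $\omega(P)\ge|P|^{1/s}/(8\Lambda^2)$.
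\end{proof}

\section{$L$-intersecting hypergraphs}\label{sec:hyper}

This section contains the proofs of Theorem~\ref{thm:main} and its corollaries. We begin with two examples that limit any improvement.

\begin{proposition}\label{prop:lower}
Let $k\ge s\ge1$ and $r\ge3$. Among $k$-graphs with at most $s$ intersection sizes, there is one with $(r-1)^s$ edges and no sunflower with $r$ edges, and one with $\binom{k+s}{s}$ edges and no sunflower with $s+2$ edges.
\end{proposition}

\begin{proof}
For the first, take all transversals of $s$ disjoint sets of size $r-1$, and add $k-s$ common vertices to every edge. The edges of a sunflower use distinct vertices in one of the $s$ sets, so there are at most $r-1$ of them.

For the second, take all $k$-subsets of a $(k+s)$-set. A sunflower with $r'$ petals of size $t\ge1$ covers $k+(r'-1)t$ vertices, so $r'\le s+1$.
\end{proof}

The characteristic vectors of the first example span a space of dimension at most $s(r-1)+1$. So they also show that the exponent $1/s$ in Theorem~\ref{thm:geo} is optimal.

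Let $f(k,t)$ be the largest size of a uniform family of sets of size at most $k$ that has at most $t$ intersection sizes and no sunflower with $k+1$ members. This function is non-decreasing in both variables, and $f(k,0)=1$.

\begin{lemma}\label{lem:f}
For $k\ge2$ and $t\ge1$, we have $f(k,t)\le C_tk^{O(t^2)}$ and $f(k,t)\le2^{O(t^3\log^3k)}$.
\end{lemma}

\begin{proof}
By the Erd\H{o}s--Rado bound, such a family has at most $k!k^k\le2^{2k^2}$ members. The squared distances between their characteristic vectors are integers of size at most $2k$, so these vectors form a $(2k^2,t)$-set $P$. An equidistant subset of $P$ is a subfamily with one intersection size. Hence $\omega(P)\le k^2$ by Theorem~\ref{thm:deza}. Now apply Theorem~\ref{thm:geo}.
\end{proof}

To obtain the sharp dependence on $r$, we add the cores of large sunflowers to the hypergraph. Given an $L$-intersecting $k$-graph $\calH$, let $\calC$ be the smallest family that contains $E(\calH)$ and contains the core of every sunflower formed by $k+1$ of its own members. For a vertex set $T$ and an integer $c$, let $\calM(T,c)$ consist of the members of $\calC$ that have size $c$ and are inclusion-minimal among the members containing $T$.

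\begin{lemma}\label{lem:closure}
Any two distinct members of $\calC$ have intersection size in $L$, and every member of $\calC\setminus E(\calH)$ has size in $L$. Moreover,
\[
|\calM(T,c)|\le f\big(k,\,|L\cap[\,|T|,c)|\big).
\]
\end{lemma}

\begin{proof}
We add the cores one at a time. Let $S$ be a new set which is the core of a sunflower $S_0,\dots,S_k$ in the current family. Then $|S|=|S_0\cap S_1|\in L$. Let $S'$ be a current member. If $S'$ is one of the $S_i$, then $S'\cap S=S$. Otherwise, since $|S'|\le k$, the set $S'$ misses some petal $S_i\setminus S$, and $|S'\cap S|=|S'\cap S_i|\in L$. This proves the first sentence.

The intersection sizes of $\calM(T,c)$ therefore lie in $L\cap[\,|T|,c)$. This family has no sunflower with $k+1$ members, because its core would be a smaller member of $\calC$ containing $T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For each $S\in\calC$, fix a maximal collection of edges that contain $S$ and are pairwise disjoint outside $S$. It has fewer than $r$ members. Let $U(S)$ be the union of its members with $S$ removed, so that $|U(S)|\le rk$. By maximality, every edge that properly contains $S$ meets $U(S)$.

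We assign to each edge $e$ a chain $S_0\subsetneq\dots\subsetneq S_j=e$ in $\calC$. Let $S_0$ be a minimal member of $\calC$ inside $e$. As long as $S_{i-1}\ne e$, pick $x_i\in e\cap U(S_{i-1})$, and let $S_i$ be a minimal member of $\calC$ with $S_{i-1}\cup\{x_i\}\subseteq S_i\subseteq e$.

The sizes $c_i=|S_i|$ satisfy $c_0,\dots,c_{j-1}\in L$ and $c_j=k$, so there are at most $2^s$ possible sequences of sizes. Fix one, and put
\[
t_0=|L\cap[0,c_0)|,\qquad t_i=|L\cap(c_{i-1},c_i)|\quad(1\le i\le j).
\]
Then $t_0+\dots+t_j=s-j$. We have $S_0\in\calM(\varnothing,c_0)$ and $S_i\in\calM(S_{i-1}\cup\{x_i\},c_i)$. By Lemma~\ref{lem:closure}, the number of chains with these sizes is at most
\[
(rk)^j\prod_{i=0}^jf(k,t_i).
\]
Since $j\le s$, $\sum t_i^2\le s^2$ and $\sum t_i^3\le s^3$, both bounds follow from Lemma~\ref{lem:f}. If $s\le k^{1/3}/\log k$, the second bound is at most $2^{O(k)}r^k$.
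\end{proof}

By Lemma~\ref{lem:closure} with $T=\varnothing$, the family $\calC$ has at most $(s+1)f(k,s)$ inclusion-minimal members. Every edge contains one of them. Both corollaries follow from this.

\begin{proof}[Proof of Corollary~\ref{cor:kernel}]
As $0\notin L$, the minimal members of $\calC$ are non-empty and pairwise intersecting. Their union is therefore a kernel, and it has at most $k(s+1)f(k,s)$ vertices.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:DEF}]
By Lemma~\ref{lem:f}, it suffices to prove the bound when $n-k\ge(s+1)k^sf(k,s)$. We use induction on $s$. For $s=0$ there is at most one edge. Let $s\ge1$ and $l_1=\min L$.

Suppose first that some $S\in\calC$ has size $l_1$. By Lemma~\ref{lem:closure}, every edge contains $S$. For a vertex $x\notin S$, delete $S\cup\{x\}$ from the edges that contain $x$. This gives a $(k-l_1-1)$-graph on $n-l_1-1$ vertices whose intersection sizes lie in $\{l-l_1-1:l\in L\setminus\{l_1\}\}$. The value of $n-k$ is unchanged, so by induction $x$ has degree at most $\prod_{l\in L\setminus\{l_1\}}\frac{n-l}{k-l}$. Summing over the $n-l_1$ choices of $x$ counts each edge $k-l_1$ times, which gives the bound.

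Otherwise, every minimal member of $\calC$ has size greater than $l_1$. The edges containing it have at most $s-1$ intersection sizes, so there are at most $n^{s-1}$ of them by the Ray-Chaudhuri--Wilson theorem. Hence
\[
|E(\calH)|\le(s+1)f(k,s)\,n^{s-1}\le\Big(\frac nk\Big)^s\le\prod_{l\in L}\frac{n-l}{k-l}. \qedhere
\]
\end{proof}

\section{Concluding remarks}

Theorem~\ref{thm:main} determines the dependence on $r$ and shows that the dependence on $k$ is polynomial for fixed $s$. It does not determine the degree of that polynomial, which lies between $s$ and $O(s^2)$. The square arises because Lemma~\ref{lem:split} is used $s-1$ times and loses a factor $k^{O(s)}$ each time. We expect the lower bound to be closer to the truth.

\begin{conjecture}
If $|L|=s$, then every $L$-intersecting $k$-graph containing no sunflower with $r$ edges has at most $k^{O(s)}r^s$ edges.
\end{conjecture}

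This would extend our range for the sunflower conjecture from $s\le k^{1/3}/\log k$ to $s\le k/\log k$. The unrestricted conjecture is the case $s=k$, and our methods do not reach it.

For one intersection size, the extremal constructions for both the size~\cite{Deza} and the order~\cite{CKLLT} come from projective planes. Already for two sizes, we do not know the right exponents.

\begin{question}
Let $\calH$ be a $k$-graph with two intersection sizes and no sunflower with $k+1$ edges. What are the largest possible orders of magnitude of the size and of the order of $\calH$?
\end{question}

\end{document}
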